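\documentclass[11pt]{amsart}
\usepackage[hmargin=30mm, vmargin=27mm]{geometry}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\se}{\subseteq}
\newcommand{\cat}{{\upshape CAT(0)}}
\DeclareMathOperator{\Isom}{Is}

\begin{document}
\title[Flats and Abelian subgroups]{Flats and Abelian subgroups in non-positive curvature:\\ an unbounded gap between the two ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Non-positive curvature, \cat\ group, flat closing, cube complex, self-similar tiling}

\begin{abstract}
We construct cocompact, geodesically complete \cat\ cube complexes which contain flats of any prescribed dimension, although no discrete group of their isometries contains $\ZZ^2$. Hence the dimension of flats of a \cat\ group is not bounded by any function of the rank of its Abelian subgroups. We determine all pairs of values taken by these two invariants. The tools are self-similar tilings and simplicial complexes without short cycles.
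\end{abstract}
\maketitle

\section{Introduction}

Let a discrete group $\Gamma$ act properly and cocompactly by isometries on a proper \cat\ space $X$. There are two natural ways to attach a rank to this \cat\ group. The \textbf{flat rank} is the largest dimension of a Euclidean space isometrically embedded in $X$. It is also the dimension of the asymptotic cones, and it exceeds by one the dimension of the Tits boundary~\cite[Theorem~C]{Kleiner}. The \textbf{algebraic rank} is the largest $a$ such that $\Gamma$ contains $\ZZ^a$. For uniform lattices in semi-simple groups the two coincide, and one would like to know how much of this persists in general. Three relations are known.

\begin{itemize}
\item[(I)] The algebraic rank is at most the flat rank, by the flat torus theorem~\cite[II.7.1]{BH}.
\item[(II)] It is at least one if $X$ is unbounded. This is due to Swenson~\cite[Theorem~11]{Swenson}; Caprace and Monod prove analogues for locally compact groups~\cite[Corollaries~6.9 and~6.10]{CM}.
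\item[(III)] If $X$ is geodesically complete, it is at least the number of de Rham factors of $X$. Caprace and Zadnik~\cite{CZ} derive this from the structure theory of $\Isom(X)$ in~\cite{CM}.
\end{itemize}

The \emph{flat closing conjecture}, which goes back to Gromov~\cite[6.B$_3$]{Gromov}, predicted equality in~(I). It holds for real analytic manifolds~\cite{BS} and for Coxeter groups~\cite{CH}. Martelli~\cite{Martelli} recently disproved it with a four-dimensional space which contains flat planes and whose group contains no $\ZZ^2$. This leaves open whether the two ranks are at least comparable. In products of Martelli's example their ratio is at most four, and to our knowledge no \cat\ group without $\ZZ^2$ was known to admit a three-dimensional flat. The purpose of this paper is to show that the algebraic rank imposes no upper bound at all on the flat rank.

\subsection{Flats without periods}

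\begin{thm}\label{thm:main}
For every $n\geq 2$ there is a locally finite, geodesically complete \cat\ cube complex $X$ of dimension $n$ with the following properties.
\begin{enumerate}
\item[(i)] A discrete group $\Gamma$ acts freely and cocompactly on $X$.
\item[(ii)] $X$ contains a flat of dimension $n$.
\item[(iii)] No isometry of $X$ induces a non-trivial translation on a flat plane. In particular, no discrete subgroup of $\Isom(X)$ contains $\ZZ^2$.
\end{enumerate}
\end{thm}

Thus neither geodesic completeness nor passage to the full isometry group, the two ingredients behind~(III), restores any part of the conjecture.

\medskip\noindent\textbf{The possible ranks.}
It follows that (I) and (II) are the only general relations between the two invariants.

\begin{cor}\label{cor:pairs}
There is an infinite \cat\ group of algebraic rank $a$ and flat rank $g$ if and only if $1\leq a\leq g$. The space can be chosen geodesically complete.
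\end{cor}

Likewise (III) is sharp whatever the flat ranks of the factors: a product of $d$ examples from Theorem~\ref{thm:main} has algebraic rank exactly $d$.

\medskip\noindent\textbf{Cubulated groups.}
Azuelos and Hagen~\cite{AH} prove flat closing for cube complexes with a factor system, and they record it as unknown for general cocompactly cubulated groups. Gersten asked whether an automatic group without $\ZZ^2$ must be hyperbolic (see~\cite{NTY}). Both questions have a negative answer, with flats of any dimension.

\begin{cor}\label{cor:group}
The group $\Gamma$ of Theorem~\ref{thm:main} is torsion-free, biautomatic and cocompactly cubulated, and its asymptotic cones have dimension $n$. All its Abelian subgroups are cyclic, and it contains no Baumslag--Solitar group.
\end{cor}

\subsection{Self-similar complexes}
A \textbf{plane} in a cube complex $Y$ is a local isometry $f:\RR^2\to Y$. A \textbf{period} of $f$ is a non-zero vector $v$ with $f(\,\cdot\,+v)=f$. We write $kY$ for the complex obtained by cutting each $d$-cube of $Y$ into $k^d$ cubes and giving these unit size. The core of the paper is the following.

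\begin{thm}\label{thm:selfsimilar}
For every $n\geq 2$ there are an integer $k\geq2$, a finite non-positively curved cube complex $W$ of dimension $n$ and a cellular map $\varphi:kW\to W$ such that every plane in $W$ lifts through $\varphi$ to a plane in $kW$ with the same periods. Moreover there is a local isometry $\RR^n\to W$.
\end{thm}

Since $kW$ is a rescaled copy of $W$, a period $v$ would give rise to periods $v/k, v/k^2,\dots$, which is absurd in a compact space.

\medskip\noindent\textbf{The construction.}
Each $n$-cube of $W$ carries a memory of bounded size. When the cube is subdivided, each small cube records a description of its parent and must therefore erase something. Any given item is erased only inside a small box, which we call a brick. Along a plane one can then hope to recover the item by walking around the brick.

The danger is a plane that zigzags forever between nearby bricks and changes the erased items at each turn. If the items are independent of each other, four bricks touching in the pattern of an empty square produce a torus. One should not expect a clever layout to avoid such squares in high dimension, since closed manifolds of dimension at least five have no flag triangulation without them~\cite{JS03}. We therefore make the items dependent: they are vertices of a simplex in a complex without short cycles. Bricks that use different simplices are given different sizes. Section~\ref{sec:mirrors} shows that this stops all zigzags. Sections~\ref{sec:grids} and~\ref{sec:complex} arrange for the gluing rules to describe themselves with finitely many symbols.

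\medskip\noindent\textbf{Earlier ideas.}
Kari and Papasoglu~\cite{KP} built non-positively curved square complexes from aperiodic tile sets with a view to flat closing. Forcing aperiodicity by a tile set that simulates itself is classical~\cite{Robinson,Mozes,DRS}, and collars are borrowed from~\cite{AP}. Self-similarity also drives Martelli's example, in the form of a pseudo-Anosov map. Our gluing is a variant of Davis's basic construction~\cite[Chapter~5]{Davis}. The one deep result that we use is a theorem of Januszkiewicz and \'Swi\k{a}tkowski, Theorem~\ref{thm:JS} below. The resulting complexes are very large and are not manifolds.

\section{Notation and preliminaries}

Our reference for \cat\ geometry is~\cite{BH}. The cubes of a cube complex are also called cells. The complex is \textbf{non-positively curved} if its vertex links are flag simplicial complexes, or equivalently if it is locally \cat~\cite[II.5.20]{BH}. A plane in such a complex lifts to an isometric embedding into a universal cover~\cite[II.4.14]{BH}. A subcomplex is \textbf{locally convex} if it contains a cell as soon as it contains one vertex of that cell and all its edges at this vertex. It is then also locally convex for the metric.

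\begin{lem}\label{lem:count}
There is a constant $c(n,R)$ such that, in any \cat\ cube complex of dimension at most $n$, a disc of radius $R$ in a flat plane meets at most $c(n,R)$ open cells.
\end{lem}

\begin{proof}
Enclose the disc in an equilateral triangle of the plane, and choose three cells containing its corners. The smallest convex subcomplex containing these cells contains the triangle. Each of its hyperplanes separates two of the at most $3\cdot2^n$ vertices of the three cells. The number of hyperplanes separating two vertices is at most $\sqrt n$ times their distance. This bounds the number of hyperplanes of the subcomplex, hence its number of cells.
\end{proof}

Let $B$ be a finite set of \textbf{colours}. A \textbf{$B$-complex} is a finite simplicial complex with vertices coloured by $B$ in which every simplex lies in a \textbf{chamber}, that is, a simplex with exactly one vertex of each colour. A \textbf{$b$-panel} is a chamber deprived of its vertex of colour $b$. We call the complex \textbf{$N$-large} if it is flag and has no induced cycle of length between $4$ and $N$.

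\begin{thm}[Januszkiewicz--\'Swi\k{a}tkowski]\label{thm:JS}
Given $B$, $N$ and integers $M_b\geq2$ for $b\in B$, there is an $N$-large $B$-complex in which every $b$-panel lies in exactly $M_b$ chambers.
\end{thm}

Indeed, Proposition~19.1 of~\cite{JS06} provides, in any dimension, a simplex of finite groups with trivial group on the top face, arbitrary prescribed finite groups on the faces of codimension one, and $N$-large links in its local developments. Take the link at a vertex.

\begin{lem}\label{lem:separate}
Let $L$ be a set of at most $N$ vertices of an $N$-large $B$-complex, and let $v_1,v_2\in L$ be distinct and non-adjacent. Then there are a (possibly empty) simplex $t\se L$ which is not a chamber and a partition $L\setminus t=L_1\sqcup L_2$ such that $v_i\in L_i$ and no edge joins $L_1$ to $L_2$.
\end{lem}

\begin{proof}
The graph induced on $L$ is chordal. Its maximal cliques are therefore the nodes of a tree in which the cliques containing any given vertex form a subtree~\cite{Gavril}. The subtrees of $v_1$ and $v_2$ are disjoint, so some edge of the tree separates them. Let $t$ be the intersection of the two cliques at the ends of this edge. It is a proper face of a simplex, hence not a chamber. The subtree of any vertex outside $t$ lies on one side of the edge, and this gives the partition.
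\end{proof}

\section{Gluing along mirrors}\label{sec:mirrors}

Fix $n$, a number $\Delta\geq\sqrt n$ and a finite set $B$. Let $\K$ be an $N$-large $B$-complex with $N\geq |B|\,c(n,4\Delta)$, and let $\Ch$ be its set of chambers.

Let $Y$ be a finite non-positively curved cube complex of dimension at most $n$. A \textbf{mirror structure} on $Y$ consists of the following data. First, an open set $U\se Y$, union of open cells, with a cellular decomposition $U=V\times\Ch$. Second, for each $b\in B$, a possibly empty locally convex subcomplex $Y_b=V_b\times\Ch$ contained in $U$, called a mirror. We require:
\begin{itemize}
\item[(M1)] each component of $Y_b$ is simply connected and has diameter at most $\Delta$ for its length metric;
\item[(M2)] the $5\Delta$-neighbourhood of $Y_b$ lies in $U$.
\end{itemize}
Let $Y^+$ be the quotient of $Y$ in which $(y,c)$ and $(y,c')$ are identified whenever the chambers $c,c'$ differ only in colours $b$ with $y\in V_b$.

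\begin{prop}\label{prop:lift}
The cube complex $Y^+$ is non-positively curved. Every plane in $Y^+$ lifts to a plane in $Y$ with the same periods.
\end{prop}

\begin{proof}
Let $U^+$ be the image of $U$, and $A$ the image of the union of the mirrors. By~(M2), the $5\Delta$-neighbourhood of $A$ lies in $U^+$. A point $z\in U^+$ is a pair $(y,\lambda(z))$, where $y\in V$ and $\lambda(z)$ is a simplex of $\K$ whose missing colours are exactly those $b$ with $y\in V_b$. The simplex $\lambda$ is constant on open cells, and $\lambda(z)\se\lambda(z')$ for $z'$ close enough to $z$. Since the mirrors are locally convex, we have:
\begin{equation}\label{eq:union}
\text{\emph{the simplex of a cell is the union of the simplices of its edges at any one vertex.}}
\end{equation}

\smallskip\noindent\emph{Curvature.}
Only the links of vertices in $A$ are affected by the gluing. By~\eqref{eq:union}, a cell at such a vertex is determined by its edges there. Suppose that several edges pairwise span squares. Their components in $V$ span a cube, since $Y$ is non-positively curved. Their simplices span a simplex, since $\K$ is flag. Thus the edges span a cube of $Y^+$.

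\smallskip
Now let $f$ be a plane in $Y^+$. For a simplex $t$ that is not a chamber, set $A_t=\{z\in U^+:\lambda(z)\se t\}$.

\smallskip\noindent\emph{Step 1: the components of $f^{-1}(A_t)$ are convex, have diameter at most $\Delta$ and form a locally finite family.}
Let $b$ be a colour missing from $t$. Then $A_t$ is a subcomplex of the image of $Y_b$, and it is locally convex by~\eqref{eq:union}. So $f^{-1}(A_t)$ is a closed, locally convex subset of $\RR^2$. Its components are therefore convex and form a locally finite family. Choose a chamber $c\supseteq t$. The map $(y,\lambda)\mapsto(y,c)$ is a continuous section $A_t\to Y_b$. Hence the restriction of $f$ to a component factors through a component of $Y_b$. By~(M1), its lift to the universal cover of $Y^+$ has diameter at most $\Delta$. This lift is an isometric embedding, whence the bound.

\smallskip\noindent\emph{Step 2: if $d(f(e),A)<\Delta$, then the simplices $\lambda(f(e'))$ with $|e'-e|\leq2\Delta$ lie in a common simplex.}
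The closed disc $\mathbf D$ of radius $4\Delta$ around $e$ is mapped into $U^+$. Let $L$ be the set of vertices of all $\lambda(f(e'))$ with $e'\in\mathbf D$. By Lemma~\ref{lem:count}, $|L|\leq N$. If the assertion fails, there are $e_1,e_2$ within $2\Delta$ of $e$ and distinct non-adjacent vertices $v_i\in\lambda(f(e_i))$. Take $t,L_1,L_2$ from Lemma~\ref{lem:separate}.

For $e'\in\mathbf D\setminus f^{-1}(A_t)$, the non-empty simplex $\lambda(f(e'))\setminus t$ lies in one of $L_1$, $L_2$. Which one is a locally constant function of $e'$. Hence $f^{-1}(A_t)$ separates $e_1$ from $e_2$ in $\mathbf D$. On the other hand, by Step~1 the segment $[e_1,e_2]$ meets only finitely many components of $f^{-1}(A_t)$. These are disjoint compact convex sets of diameter at most $\Delta$. Going closely around each of them gives a path from $e_1$ to $e_2$ in $\mathbf D\setminus f^{-1}(A_t)$, a contradiction.

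\smallskip\noindent\emph{Step 3: the lift.}
For $e$ as in Step~2, let $c(e)$ be the union of the simplices $\lambda(f(e'))$ with $|e'-e|\leq\Delta$. It is a simplex by Step~2. It is a chamber, since otherwise $f^{-1}(A_{c(e)})$ would contain a disc of diameter $2\Delta$, contrary to Step~1. By Step~2 again, $c(e)$ is locally constant in $e$. We lift $f(e)=(y,\lambda)$ to $(y,c(e))$. Outside $f^{-1}(A)$ there is only one possible lift, and the two definitions agree where both apply.

The quotient map preserves lengths of paths, so the lift is again a local isometry. Its definition commutes with translations of $\RR^2$, so it has the same periods as $f$.
\end{proof}

\section{A hierarchy of grids}\label{sec:grids}

This section sets up finitely many symbols that will govern the gluing. Nothing in it depends on a complex $\K$.

\subsection{Zones and bricks}
Fix $n\geq2$. List the subsets of $\{1,\dots,n\}$ as $J_1,\dots,J_m$, where $m=2^n$. Set
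$$u_s=3^{m-s},\qquad \Delta=4\sqrt n\,3^m,\qquad k=4D,$$
where $D>5\Delta$ is a power of $3$. Consider in $\RR^n$ the fine grid with vertex set $\ZZ^n$ and the coarse grid with vertex set $k\ZZ^n$. A \textbf{wall} of a grid is an affine hyperplane contained in its $(n-1)$-skeleton. A wall of the fine grid is \textbf{old} if it is a wall of the coarse grid, and \textbf{new} otherwise. The \textbf{position} of a point, or of a fine cell, is its image in $\TT=\RR^n/k\ZZ^n$.

A cell has \textbf{class} $s$ if $J_s$ is the set of coordinates that are constant on it. The \textbf{zone} $Z(F)$ of a coarse cell $F$ is the closed $n$-cube of side $2D$ with the same centre as $F$. The zones tile $\RR^n$. If $F$ has class $s$, we cut $Z(F)$ into closed cubes of side $2u_s$, the \textbf{bricks} of class $s$. The \textbf{colour} of a brick is its image in $\TT$, and $B$ is the set of colours. We use the same letter for a brick and its colour. Two facts are immediate.
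\begin{itemize}
\item[(Z1)] If an open coarse cell meets the open $D$-neighbourhood of $Z(F)$ for the supremum norm, then $F$ is one of its faces (possibly the cell itself).
\item[(Z2)] The walls bounding a brick of class $s$ lie at odd multiples of $u_s$. In particular they are new.
\end{itemize}

\subsection{Ancestors and events}
Choose grids $\G_\ell$ in $\RR^n$, for $\ell\in\ZZ$, made of axis-parallel cubes of side $k^\ell$. We require that $\G_\ell$ subdivides $\G_{\ell+1}$ and that no hyperplane is a wall of all these grids. Each pair $(\G_\ell,\G_{\ell+1})$ is a copy of the picture above. So the cells of $\G_\ell$ have positions, and there are zones and bricks of level $\ell$. From now on \emph{cube} means $n$-dimensional cell, and a \emph{facet} is a face of codimension one of a cube.

The \textbf{level} of a wall is the largest $\ell$ for which it is a wall of $\G_\ell$. Let $\sigma$ be a cell of $\G_j$. For $\ell\geq j$, its \textbf{ancestor} $\sigma_\ell$ is the smallest cell of $\G_\ell$ containing it. The \textbf{events} of $\sigma$ are the levels of the walls of $\G_j$ containing $\sigma$; there are at most $n$ of them. Thus $\ell$ is an event if and only if $\sigma_\ell$ lies in a new wall. A brick containing $\sigma_\ell$ always means a brick of level $\ell$. From (Z2) we get:
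\begin{itemize}
\item[(Z3)] If $\ell$ is not an event of $\sigma$, then exactly one brick contains $\sigma_\ell$. This brick contains $\tau_\ell$ for every cell $\tau\supseteq\sigma$ of $\G_j$.
\end{itemize}

\subsection{Registers and types}
Take disjoint ordered sets $R_1,\dots,R_m$, each with $2^n(2n+1)+1$ elements. The elements of their union $R$ are called \textbf{registers}. We shall assign to every cell $F$ of class $s$, in every grid, a register $\varrho(F)\in R_s$. The \textbf{register of a brick} in $Z(F)$ is then $\varrho(F)$.

The \textbf{mark} $\mu(\sigma)$ of a cell consists of its position together with the register of each brick containing it. The \textbf{type} of $\sigma$ consists of $\mu(\sigma)$ and of the pairs $(\mu(\sigma_\ell),\mu(\sigma_{\ell+1}))$, one for each event $\ell$. The values of the levels are not part of the type. There are finitely many types, and at most $2^n(2n+1)$ registers occur in any one of them. We impose the rule
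\begin{equation}\label{eq:rule}
\text{\emph{$\varrho(\sigma)$ is the first element of $R_s$ that does not occur in the type of $\sigma$,}}
\end{equation}
where $s$ is the class of $\sigma$. The type of a cell involves only finitely many values of $\varrho$, all taken on coarser grids. So we may choose $\varrho$ arbitrarily above any given level and satisfy~\eqref{eq:rule} at all other levels. By compactness there is an assignment satisfying~\eqref{eq:rule} everywhere. We fix one.

Call $\ell\geq j$ \textbf{relevant} for a cell $\sigma$ of $\G_j$ if $\ell\in\{j,j+1\}$, or if $\ell$ or $\ell-1$ is an event of $\sigma$.

\begin{lem}\label{lem:registers}
\textup{(i)} If $F$ is a face of $\tau$, then $\varrho(F)$ does not occur in the type of $\tau$.

\textup{(ii)} If $\ell<\ell'$ are relevant for $\sigma$, then a brick containing $\sigma_\ell$ and a brick containing $\sigma_{\ell'}$ have different registers.
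\end{lem}

\begin{proof}
Every event of $\tau$ is an event of $F$, and every brick containing $\tau_\ell$ contains $F_\ell$. So each register in the type of $\tau$ occurs in the type of $F$, and (i) follows from~\eqref{eq:rule}. For (ii), the mark of $\sigma_{\ell'}$ is part of the type of $\sigma_{\ell+1}$. By~(Z1), a brick containing $\sigma_\ell$ lies in the zone of a face of $\sigma_{\ell+1}$. Now apply~(i).
\end{proof}

\subsection{Collars}
The \textbf{collar} of a cell $\sigma$ records the types of all faces of all cubes that meet $\sigma$, as a function of their location relative to $\sigma$. It restricts to the collar of any face of $\sigma$. Let $\C$ be the finite set of collars of all cells of all the grids $\G_\ell$.

\begin{lem}\label{lem:collar}
Let $\sigma$ be a cell of $\G_\ell$ contained in $Z(F)$. The collar of $\sigma$ depends only on the position $p$ of $\sigma$ and on the collar $\gamma$ of $F$.
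\end{lem}

\begin{proof}
Let $\tau$ be a face of a cube meeting $\sigma$. By~(Z1), $\tau_{\ell+1}$ contains $F$. The type of $\tau$ is determined by its position, the type of $\tau_{\ell+1}$ and the values of $\varrho$ on the faces of $\tau_{\ell+1}$. By~\eqref{eq:rule}, all of this can be read from $\gamma$.
\end{proof}

We denote this collar by $\Phi(p,\gamma)$. It is defined whenever $\gamma$ is the collar of a cell of some class $s$ and $p$ lies in the zone of class $s$ in $\TT$.

\section{The self-similar complex}\label{sec:complex}

\subsection{States and tests}
By Theorem~\ref{thm:JS}, fix an $N$-large $B$-complex $\K$ with $N\geq|B|\,c(n,4\Delta)$ in which every panel lies in exactly $|\C|$ chambers. For each $b\in B$, choose a map $\iota_b:\Ch\to\C$ that is bijective on the set of chambers containing any given $b$-panel. Thus one can write any collar into a chamber by replacing its vertex of colour $b$, and in exactly one way.

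A \textbf{state} is a family of chambers $x=(x_r)_{r\in R}$. Let $q$ be a cube of $\G_j$ and $\ell\geq j$. Let $b$ be the brick containing $q_\ell$, let $r$ be its register, and let $p$ be the position of $q_\ell$. The \textbf{index} and the \textbf{reading} of level $\ell$ of the pair $(q,x)$ are
$$\iota_\ell(q,x)=\iota_b(x_r),\qquad \kappa_\ell(q,x)=\Phi\big(p,\iota_\ell(q,x)\big).$$
The reading is undefined if the index is the collar of a cell whose class is not that of $b$. When defined, it is the collar of some cube, which need not be the actual collar of $q_\ell$. We restrict it to faces of $q_\ell$ by identifying the two cubes by a homothety of positive ratio.

Let $F$ be the face of $q_{\ell+1}$ whose zone contains $q_\ell$. The pair $(q,x)$ \textbf{passes the test of level $\ell$} if $\kappa_{\ell+1}(q,x)$ is defined and its restriction to $F$ equals $\iota_\ell(q,x)$.

Let $\sigma$ be a cell of $\G_j$. The \textbf{truncation} $x^\sigma$ is the family of simplices obtained from $x$ as follows: for each event $\ell$ of $\sigma$ and each brick $b$ containing $\sigma_\ell$, delete the vertex of colour $b$ from the chamber in the register of $b$. The truncation depends only on $x$ and the type of $\sigma$. For a cube $q\supseteq\sigma$, the reading of level $j$ and the tests at the events of $\sigma$ depend only on $x$, the type of $\sigma$ and the location of $q$ relative to $\sigma$.

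\begin{lem}\label{lem:reading}
Let $q,q'$ be cubes of $\G_j$ containing a cell $\sigma$. Assume that $(q,x)$ and $(q',x')$ pass the tests at all events of $\sigma$, and that $x^\sigma=x'^{\sigma}$.
\begin{enumerate}
\item[(i)] If $\ell$ is relevant for some face of $\sigma$, then the two readings of level $\ell$ are either both undefined or have the same restriction to $\sigma_\ell$.
\item[(ii)] If $\ell=j$, or if $\ell$ is an event of some face of $\sigma$, then the test of level $\ell$ has the same outcome for both pairs.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We use descending induction on $\ell$. Suppose first that $\ell$ is not an event of $\sigma$. By~(Z3), $q_\ell$ and $q'_\ell$ lie in the same brick. Apply Lemma~\ref{lem:registers}(ii) to a face of $\sigma$ for which $\ell$ is relevant; the events of $\sigma$ are events of this face. It shows that the truncation does not affect the register of this brick. So the two indices are equal, say to $\gamma$. Both restrictions, if defined, are $\Phi(p,\gamma)$, where $p$ is the position of $\sigma_\ell$.

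Suppose now that $\ell$ is an event of $\sigma$. Then $\ell+1$ is relevant for $\sigma$. The readings of level $\ell+1$ are defined because the tests are passed, and by induction they have a common restriction $\gamma$ to $\sigma_{\ell+1}$. By~(Z1), $q_\ell$ and $q'_\ell$ lie in zones of faces of $\sigma_{\ell+1}$. The tests say that the two indices are the restrictions of $\gamma$ to these faces. Take an actual cell with collar $\gamma$ and subdivide it. Both readings of level $\ell$ restrict to the collar of the cell that corresponds to $\sigma_\ell$ in this subdivision.

(ii) If $\ell$ is an event of $\sigma$, both pairs pass. Otherwise the two indices of level $\ell$ are equal, as above. They are compared with the restrictions of the readings of level $\ell+1$ to one and the same face of $\sigma_{\ell+1}$. These agree by~(i).
\end{proof}

\subsection{Tiles and labels}
A \textbf{tile} is a pair $(\kappa,x)$, where $\kappa$ is the collar of a cube $q$ of some $\G_j$ and $x$ is a state with $\kappa_j(q,x)=\kappa$. There are finitely many tiles. There is at least one, since the required index can be written into the register of the brick containing $q$. We view each tile as a copy of $[0,1]^n$. A \textbf{model} of the tile is any cube of the hierarchy whose faces have the types prescribed by $\kappa$. The definitions that follow do not depend on the choice of a model $q$.

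A facet of the tile is \textbf{sealed} if $(q,x)$ fails the test at the level of the wall containing that facet. The tile is \textbf{good} if it passes the test of level $j$; equivalently, if its facets in new walls are not sealed. The \textbf{hull} $\hat\sigma$ of a face $\sigma$ is the intersection of the unsealed facets containing $\sigma$, or the whole tile if there is none. The \textbf{label} of $\sigma$ is the triple
$$\big(\text{position of }\sigma,\ \ \text{type of }\hat\sigma,\ \ x^{\hat\sigma}\big).$$

\begin{lem}\label{lem:labels}
Suppose that faces of two tiles have the same label. Then their hulls have the same collar, and corresponding faces of these hulls have the same label. Moreover, if one tile is good, so is the other.
\end{lem}

\begin{proof}
Choose a cell $\sigma$ of $\G_j$ having the common type of the two hulls. Lemma~\ref{lem:reading}(i) with $\ell=j$ shows that the collars of the two tiles have the same restriction to the hulls. We may thus choose $\sigma$ to have this collar, and then both tiles have models containing $\sigma$. By Lemma~\ref{lem:reading}(ii), they are simultaneously good, and corresponding facets that meet $\sigma$ without containing it are simultaneously sealed. So corresponding faces of $\sigma$ have the same hull. The truncation at such a hull is obtained from $x^\sigma$ by deleting further vertices, so the labels agree.
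\end{proof}

We define $W$ by gluing the tiles, by translations, along all faces with equal labels. By Lemma~\ref{lem:labels}, this is a finite cube complex whose cells are the labels. Distinct faces of a tile have distinct positions, so the cells are embedded. The union $W^{\mathrm{good}}$ of the good tiles is a union of components of $W$.

\begin{prop}\label{prop:npc}
$W$ is non-positively curved.
\end{prop}

\begin{proof}
Let $v$ be a vertex of a tile and $\sigma=\hat v$. By the definition of labels and Lemma~\ref{lem:labels}, the link of $v$ is the join of its link in $\sigma$, which is a simplex, with the link of the cell $\sigma$ in $W$. It suffices to show that the latter is a flag complex. Realise the collar of $\sigma$ by a cell of $\G_j$, still denoted by $\sigma$. Let $q\supseteq\sigma$ be a model of the given tile and $x$ its state.

A \emph{slot} is a pair $(\ell,b)$, where $\ell$ is an event of $\sigma$ and $b$ is a brick containing $\sigma_\ell$. Thus the slots index the vertices deleted in $x^\sigma$. A \emph{filling} of a set of slots assigns a vertex of colour $b$ to each $(\ell,b)$ in the set, subject to one condition: for every register $r$, the vertices assigned to bricks with register $r$ span a simplex together with $x^\sigma_r$. For a cell $\tau\supseteq\sigma$ of $\G_j$, let $S(\tau)$ be the set of slots $(\ell,b)$ with $\tau_\ell\not\se b$.

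\emph{We claim that the cells of $W$ which contain $\sigma$ and extend it in the same directions as $\tau$ correspond bijectively to the fillings of $S(\tau)$, and that passing to a face corresponds to restriction.}

Suppose first that $\tau$ is a cube $q'$. For each event $\ell$ of $\sigma$, exactly one slot $(\ell,b_\ell)$ lies outside $S(q')$. So a filling prescribes a state $x'$ with $x'^\sigma=x^\sigma$, except for one vertex in the register of each $b_\ell$. These registers are distinct by Lemma~\ref{lem:registers}(ii). Let $F_\ell$ be the face of $\sigma_{\ell+1}$ whose zone contains $b_\ell$. If $(q',x')$ is to pass the tests at the events of $\sigma$, then Lemma~\ref{lem:reading}(i) forces
\begin{equation}\label{eq:forced}
\iota_\ell(q',x')=\kappa_{\ell+1}(q,x)\big|_{F_\ell}.
\end{equation}
This determines the missing vertices.

Conversely, define the missing vertices by~\eqref{eq:forced}, and run the descending induction of Lemma~\ref{lem:reading}(i). At an event $\ell$, the readings of level $\ell+1$ of $(q,x)$ and $(q',x')$ already agree on $\sigma_{\ell+1}$. So $(q',x')$ passes the test by~\eqref{eq:forced}, and the induction proceeds. At level $j$ we find that $\kappa_j(q',x')$ restricts to the collar of $\sigma$. Hence $(\kappa_j(q',x'),x')$ is a tile with model $q'$, and its face $\sigma$ has the given label. This proves the claim for cubes.

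For general $\tau$, choose a cube $q'\supseteq\tau$. Any filling of $S(\tau)$ extends to one of $S(q')$, because every simplex lies in a chamber. For the resulting tile, $x'^\tau$ consists of $x^\sigma$, the filling of $S(\tau)$, and the vertices in those slots $(\ell,b_\ell)$ for which $\ell$ is not an event of $\tau$. For such an $\ell$, the brick $b_\ell$ is the only one containing $\tau_\ell$, by~(Z3). So the vertex in $(\ell,b_\ell)$ is determined by the filling of $S(\tau)$ and by~\eqref{eq:forced}, independently of $q'$. The claim follows.

Finally, bricks are boxes. Hence $S(\tau)$ is the union of the sets $S(e)$, where $e$ runs over the cells with $\sigma\se e\se\tau$ and $\dim e=\dim\sigma+1$. So a simplex in the link of $\sigma$ is determined by its vertices. If several vertices of the link are pairwise adjacent, then they extend $\sigma$ along distinct coordinate axes and their fillings are pairwise compatible. As $\K$ is flag, these fillings combine into a single one, and the vertices span a simplex.
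\end{proof}

\begin{lem}\label{lem:bad}
Every plane in $W$ has its image in $W^{\mathrm{good}}$.
\end{lem}

\begin{proof}
Consider a tile that is not good. Let $E$ be the intersection of its facets that lie in old walls, or the whole tile if there is none. No two of these facets are opposite, so $E$ is non-empty. All other facets are sealed, so the hull of every face contains $E$. By Lemma~\ref{lem:labels}, two such tiles that meet have the same cell $E$. The linear contraction of the tile onto the centre of $E$ moves each point within the hull of its face. These contractions therefore fit together, and every component outside $W^{\mathrm{good}}$ is contractible. Such a component is a compact \cat\ space and contains no plane.
\end{proof}

\subsection{The substitution}
Set $Y=kW$. Identifying each tile with $[0,k]^n$ gives a position map $\pi:Y\to\TT$. Let $U_s\se\TT$ be the open $D$-neighbourhood, for the supremum norm, of the zone of class $s$.

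A point $y\in\pi^{-1}(U_s)$ in a tile $(\kappa,x)$ determines a face $F$ of class $s$ of this tile, near whose zone it lies. By~(Z1), $F$ is a face of the open cell of $W$ containing $y$. We call the chamber $x_{\varrho(F)}$ the \textbf{$s$-th coordinate} of $y$. By Lemma~\ref{lem:registers}(i), $\varrho(F)$ occurs in the type of no face containing $F$. So this coordinate can be read from the label of the cell containing $y$. It can also be changed at will: the result is again a tile with collar $\kappa$, and the facets containing $F$ keep their status. We thus obtain cellular decompositions
\begin{equation}\label{eq:product}
\pi^{-1}(U_s)=V_s\times\Ch\qquad(s=1,\dots,m).
\end{equation}
Since the sets $R_s$ are disjoint, changing one coordinate does not affect the others, and such changes commute.

Write $y\sim y'$ if $y'$ is obtained from $y$ by changing, for each $s$, its $s$-th coordinate only in the colours of the bricks of class $s$ that contain $\pi(y)$.

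Let $(\kappa,x)$ be a tile, and choose a cube $q$ of some $\G_{j+1}$ with collar $\kappa$. Let $q^-\se q$ be a cube of $\G_j$, lying in the brick $b\se Z(F)$. The corresponding \textbf{child} of the tile is $(\kappa^-,x^-)$. Here $\kappa^-$ is the collar of $q^-$, and $x^-$ is obtained from $x$ by replacing the vertex of colour $b$ of $x_{\varrho(F)}$ so that
$$\iota_b\big(x^-_{\varrho(F)}\big)=\kappa|_F .$$
By Lemma~\ref{lem:collar}, the child is a tile, and it depends only on $(\kappa,x)$ and on the position of $q^-$.

\begin{prop}\label{prop:subst}
Sending each small cube to the corresponding child defines a cellular map $\varphi:Y\to W$ with image $W^{\mathrm{good}}$. Moreover, $\varphi(y)=\varphi(y')$ if and only if $y\sim y'$.
\end{prop}

\begin{proof}
We keep the notation above. The register $\varrho(F)$ does not occur in the type of $q$. Hence $\kappa_{j+1}(q^-,x^-)=\kappa$, and the child is good. A facet of $q^-$ in an old wall lies in a facet of $q$ that contains $F$. The test for this facet does not involve $\varrho(F)$, so it has the same outcome for the child as for the parent.

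Let $\sigma$ be a face of $q^-$ and $\tau=\sigma_{j+1}$. By the preceding paragraph, $\hat\sigma$ extends $\sigma$ only in directions normal to old walls, and $\hat\sigma_{j+1}=\hat\tau$. By~(Z2), the same bricks contain $\sigma$ and $\hat\sigma$. Let $\bar x$ be obtained from $x^{\hat\tau}$ by further deleting, for each brick $b'\supseteq\sigma$, the vertex of colour $b'$ in the register of $b'$. We claim that the label of $\sigma$ in the child and the triple
\begin{equation}\label{eq:triple}
\big(\text{position of }\sigma,\ \ \text{collar of }\hat\tau,\ \ \bar x\big)
\end{equation}
determine each other.

The triple determines the type of $\hat\sigma$ by Lemma~\ref{lem:collar}. If $j$ is an event of $\sigma$, then $(x^-)^{\hat\sigma}=\bar x$. Otherwise $b$ is the only brick containing $\sigma$, and $(x^-)^{\hat\sigma}$ is $\bar x$ completed by the vertex that encodes $\kappa|_F$. Here $F$ is a face of $\hat\tau$, so this vertex is determined by the triple. Conversely, the label clearly determines the position and $\bar x$. It determines the collar of $\hat\tau$ by Lemmas~\ref{lem:labels} and~\ref{lem:reading}(i), since this collar is the restriction of $\kappa_{j+1}(q^-,x^-)$. The claim is proved.

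By Lemma~\ref{lem:labels}, the triple~\eqref{eq:triple} depends only on the cell of $Y$ represented by $\sigma$. So $\varphi$ is well defined. Two cells of $Y$ have the same triple exactly when they are related by $\sim$. This gives the description of the fibres.

It remains to see that every good tile $(\kappa^-,x)$ is a child. Let $\kappa$ be its reading of level $j+1$. Choose a cube $q$ with collar $\kappa$, and in it the small cube $q^-$ at the position of the given tile. As the test of level $j$ is passed, $q^-$ has collar $\kappa^-$ by Lemma~\ref{lem:collar}. So $q^-$ is a model of the given tile, and $\kappa_{j+1}(q,x)=\kappa$. Thus $(\kappa,x)$ is a tile, and its child at $q^-$ is $(\kappa^-,x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:selfsimilar}]
Let $Y_s$ be the quotient of $Y$ by the part of $\sim$ that changes only the coordinates $1,\dots,s$. Thus $Y_0=Y$, which is non-positively curved by Proposition~\ref{prop:npc}, and $Y_m=W^{\mathrm{good}}$ by Proposition~\ref{prop:subst}. We show that each $Y_s$ is obtained from $Y_{s-1}$ by the gluing of Section~\ref{sec:mirrors}.

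The position map and the $s$-th decomposition~\eqref{eq:product} descend to $Y_{s-1}$. As mirrors we take the preimages of the bricks of class $s$; the other colours get empty mirrors. The mirrors are locally convex because bricks are boxes. Condition~(M2) holds because $D>5\Delta$.

For~(M1), let $b$ be a brick of class $s$. Its side is $2u_s$. So in each coordinate direction it meets at most one wall situated at a multiple of $3u_s$. Choose a vertex $z\in b$ lying on all these walls, and contract $b$ linearly onto $z$. The old walls lie at multiples of $3u_s$, and so do the walls bounding bricks of class less than $s$. Hence a point of $b$ in such a wall stays in it during the contraction, and no point crosses such a wall. The contraction therefore lifts to the preimage of $b$ in $Y$ and descends to $Y_{s-1}$. It retracts the mirror onto a finite set along paths of length at most $2u_s\sqrt n$. So each component of the mirror is contractible and has diameter at most $4u_s\sqrt n\leq\Delta$.

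By Proposition~\ref{prop:lift} and induction, all $Y_s$ are non-positively curved, and planes lift from $Y_s$ to $Y_{s-1}$ with the same periods. Together with Lemma~\ref{lem:bad}, this lifts every plane in $W$ to $Y$.

Finally, iterating $\varphi$ on a tile gives maps $[0,k^i]^n\to W$ that send unit cubes onto tiles by translations. As $W$ is finite, a diagonal argument gives such a map on all of $\RR^n$. It is injective on links, since distinct edges at a vertex have distinct oriented directions. The images of links are full, since no square of $W$ has two opposite directions at a corner. Hence this map is a local isometry.
\end{proof}

\begin{cor}\label{cor:noperiod}
No plane in $W$ has a period.
\end{cor}

\begin{proof}
If a plane in $W$ has period $v$, then its lift to $kW$, rescaled by $1/k$, is a plane in $W$ with period $v/k$. Iterating gives arbitrarily short closed local geodesics in the compact locally \cat\ space $W$. This is impossible.
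\end{proof}

\section{Geodesic completeness and the full isometry group}

One more gluing makes the complex geodesically complete and controls all its isometries.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B'$ be the set of $(n-1)$-cells of $W$. For $\beta\in B'$, let $d_\beta\geq1$ be the number of tiles containing $\beta$. Choose integers $M_\beta\geq3$ such that the products $d_\beta M_\beta$ are pairwise distinct. By Theorem~\ref{thm:JS}, take an $N'$-large $B'$-complex, with $N'\geq|B'|\,c(n,4\sqrt n)$, in which each $\beta$-panel lies in $M_\beta$ chambers. Let $\Ch'$ be its set of chambers.

The cells of $W$ are embedded, so the subcomplexes $\beta\times\Ch'$ form a mirror structure on $W\times\Ch'$, with $U$ the whole complex and $\Delta=\sqrt n$. Let $W^+$ be the glued complex and $\mathrm{pr}:W^+\to W$ the projection. By Proposition~\ref{prop:lift}, $W^+$ is non-positively curved.

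A local isometry $\RR^n\to W$ lifts to $W\times\Ch'$ and so yields a local isometry $\RR^n\to W^+$. Let $X$ be the universal cover of the component containing its image, and $\Gamma$ the deck group. Then (i) and (ii) hold. Every cell of $X$ lies in an $n$-cube, and an $(n-1)$-cell above $\beta$ lies in exactly $d_\beta M_\beta\geq3$ of them. So $X$ has no free face, and it is geodesically complete~\cite[II.5.10]{BH}.

The set of manifold points of $X$ is open and avoids the open $(n-1)$-cells. It is therefore the union of the open $n$-cubes. Hence any $g\in\Isom(X)$ is a cubical automorphism. Since the numbers $d_\beta M_\beta$ are distinct, $g$ maps each $(n-1)$-cell to one with the same image in $W$. The facets of a tile are distinct cells of $W$, and they determine the tile because links are simplicial. Consequently the natural map $X\to W$ is invariant under $g$.

Let now $E\se X$ be a flat plane, and $f:E\to W^+$ its projection. By Proposition~\ref{prop:lift}, $f$ lifts to a plane in $W\times\Ch'$. So $\mathrm{pr}\circ f$ is a plane in $W$. If $g$ induced a non-trivial translation on $E$, this plane would have a period, contradicting Corollary~\ref{cor:noperiod}.

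Finally, $\Isom(X)$ is totally disconnected and cocompact, so its elements are semi-simple~\cite[Corollary~6.3]{CM}. By the flat torus theorem, a discrete subgroup isomorphic to $\ZZ^2$ would act by translations on some flat plane. This proves~(iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pairs}]
The inequalities are necessary by (I) and~(II). If $a=g$, take $\ZZ^a$ acting on $\RR^a$. Otherwise apply Theorem~\ref{thm:main} with $n=g-a+1$, and let $\Gamma\times\ZZ^{a-1}$ act on $X\times\RR^{a-1}$. This space has dimension $g$ and contains a flat of dimension $g$. The group $\Gamma$ has algebraic rank one, so the product has algebraic rank $a$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
The group $\Gamma$ is the fundamental group of a finite non-positively curved cube complex. It is therefore torsion-free, and it is biautomatic by~\cite{NR}. Its asymptotic cones have dimension $n$ by~\cite[Theorem~C]{Kleiner}. Its Abelian subgroups are finitely generated~\cite[II.7.6]{BH} and of rank at most one, hence cyclic. Every non-trivial element has positive translation length, so a relation $\gamma\alpha^p\gamma^{-1}=\alpha^{p'}$ with $\alpha\neq1$ forces $|p|=|p'|$. The Baumslag--Solitar groups with $|p|=|p'|$ contain $\ZZ^2$.
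\end{proof}

\end{document}
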